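# Nearsightedness of Coulomb matter in reduced Hartree–Fock theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reduced Hartree–Fock equations with the full Coulomb interaction for arbitrary arrangements of nuclei with locally bounded charge, point nuclei included. We assume no periodicity, smallness, spectral gap or stability condition. At positive temperature, if the nuclei leave no large voids, the infinite system has exactly one solution. Its potential, density, energy density and forces depend exponentially weakly on distant nuclei. At zero temperature every arrangement has a solution. The nuclei within distance $R$ determine the electric field up to a root-mean-square error $O(R^{-1})$, and the energy per volume up to $O(R^{-2})$, in metals as well as insulators. We deduce an approximation theorem for finite-range interatomic potentials. We also obtain the self-consistent equation and the thermodynamic limit for disordered Coulomb crystals.

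## 1. Introduction

Interatomic potentials and embedding methods assume that the electronic structure near a point depends only on nearby nuclei. This is a self-consistent form of Kohn's nearsightedness principle [K, PK]. Because the Coulomb interaction has long range, it can hold only through screening.

We prove it for the reduced Hartree–Fock (rHF) model, that is, Kohn–Sham theory without exchange and correlation:
$$H=-\Delta-\phi,\qquad \gamma=f_T(H),\qquad -\Delta\phi=4\pi(m-\rho).\tag{1.1}$$
Here $m$ is the nuclear charge, $\rho(x)=\gamma(x,x)$ and $f_T(\lambda)=(1+e^{\lambda/T})^{-1}$. The Fermi level is included in $\phi$. At $T=0$ we put $f_0=1_{(-\infty,0]}$, and the second equation means $1(H<0)\le\gamma\le1(H\le0)$.

### 1.1 Previous results

For the orbital-free Thomas–Fermi–von Weizsäcker (TFW) model, Catto, Le Bris and Lions [CLL1] proved existence and uniqueness for general nuclei. Nazar and Ortner [NO] proved exponential locality for smeared nuclei. Locality is also known for tight-binding models without long-range interaction [CO, T].

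For the rHF model, the best results we know are the following.

- **Periodic nuclei and local defects.** The thermodynamic limit for periodic nuclei is proved in [CLL2]. Local defects in insulators are treated in [CDL, CL]. A recent variant covers encapsulated two-dimensional and moiré materials [E].
- **Screening.** Levitt [Le] proved screening of *small* defects in a periodic crystal at $T>0$. Cancès, Levitt and Thomas [CLT] proved that the force constants of a *perfect* crystal with smeared nuclei decay exponentially at $T>0$, and algebraically for insulators at $T=0$.
- **Extended perturbations.** Lahbabi [La] treated small perturbations of a periodic insulator with *Yukawa* interaction, and posed the extension to general geometries and to the Coulomb interaction as open questions. Chenn and Zhang [CZ] treated small random perturbations of a constant background at $T>0$.
- **Disordered crystals.** Cancès, Lahbabi and Lewin [CaLL] constructed stationary energy minimizers. They obtained the self-consistent equation and the thermodynamic limit only for the Yukawa interaction, because screening estimates were missing in the Coulomb case.

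The TFW proofs rely on a scalar equation for $\sqrt\rho$. In rHF theory there is no such equation, and $\phi\mapsto\rho$ is a nonlocal map.

### 1.2 Setting

Let $B_r(x)$ be the open ball in $\mathbb R^3$, and $B_r=B_r(0)$. Put $\|V\|_{p,u}=\sup_x\|V\|_{L^p(B_1(x))}$, and define the spaces $L^p_u$ and $H^2_u$ accordingly.

Let $\mathcal M(M)$ be the set of nonnegative measures with $m(B_1(x))\le M$ for all $x$. For $L\ge1$, let $\mathcal M(M,L)$ be the subset with $m(B_L(x))\ge1/L$ for all $x$.

To remove the nuclear singularities, fix a radial probability density $\eta\in C_c^\infty(B_1\setminus\{0\})$ and set
$$Y=|x|^{-1}-\eta*|x|^{-1},\qquad \psi=\phi-Y*m .$$
Then $0\le Y\le|x|^{-1}1_{B_1}$, and $Y-|x|^{-1}$ is constant near $0$. Also $\|Y*m\|_{p,u}\le C_pM$ for $p<3$. Poisson's equation becomes
$$\Delta\psi=4\pi(\rho-\eta*m).\tag{1.2}$$

We impose the equations only in a region and leave the exterior arbitrary.

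**Definition.** A *state* in an open set $\Omega$ consists of:

- a real function $\phi\in L^2_{\rm loc}(\Omega)$;
- a self-adjoint operator $H$, bounded below, on a separable space $L^2(\Omega)\oplus\mathcal H'$, with $Hu=-\Delta u-\phi u$ for $u\in C_c^\infty(\Omega)$;
- an operator $\gamma=f_T(H)$, locally trace class in $\Omega$, whose density satisfies Poisson's equation in $\Omega$.

No constant below depends on $\mathcal H'$ or on the lower bound of $H$. A state in $\Omega$ is a state in every smaller open set. We use three special cases.

- A *global state* has $\Omega=\mathbb R^3$, $\mathcal H'=0$ and $\psi\in L^\infty$.
- A *supercell state* solves (1.1) on the torus $\mathbb R^3/\ell\mathbb Z^3$. It is a state in every ball of radius $\ell/2$.
- For compactly supported $m\ne0$, a *neutral molecule* is a minimizer of
$$\operatorname{Tr}(-\Delta\gamma)-\iint\frac{\rho(x)\,dx\,m(dy)}{|x-y|}+\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\tag{1.3}$$
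over $0\le\gamma\le1$ with $\operatorname{Tr}\gamma=m(\mathbb R^3)$. It exists and gives a global state (§3.3).

Let $g_T(\lambda)=-\int_\lambda^\infty f_T$, and let $e$ be the density of $g_T(H)$. The *(free) energy measure* of a state is
$$\mathcal E=\big(e+\tfrac12\phi\rho\big)\,dx+\tfrac12\psi\,m .$$

For a neutral molecule put $E(m)=\mathcal E(\mathbb R^3)$. Since $\int e=\operatorname{Tr}(-\Delta\gamma)-\int\phi\rho$, this equals the minimum of (1.3) plus $\frac12\iint(\eta*|\cdot|^{-1})(x-y)\,dm\,dm$. For point nuclei $m=\sum Z_j\delta_{y_j}$, the Born–Oppenheimer energy is therefore $E(m)+\sum_{i<j}Z_iZ_jY(y_i-y_j)$, up to a constant independent of the positions.

### 1.3 Results

**Theorem 1 (universal bounds and existence).** *Let $m\in\mathcal M(M)$, $T_0>0$ and $0\le T\le T_0$.*

*(a) Every state in $B_3(x)$ satisfies $\psi(x)\le C$ and $\rho(x)+|e(x)|\le C$, with $C=C(M,T_0)$.*

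*(b) Let $m\in\mathcal M(M,L)$. There are $c_0,C>0$, depending only on $M,L,T_0$, such that every state in $B_R(x)$ with*
$$R\ge32L,\qquad\phi\ge-c_0R^2\tag{1.4}$$
*satisfies $|\psi|+|\nabla\psi|\le C$ on $B_{R/2}(x)$. Global states, and supercell states with $\ell\ge32L$, satisfy this bound everywhere.*

*(c) Let $T=0$. There is $A_M$, depending only on $M$, such that $|\psi|\le A_M$ for all neutral molecules and all supercell states with $m\neq0$ and $\ell\ge8$. Every $m\in\mathcal M(M)$ has a global state with $|\psi|\le A_M$.*

**Theorem 2 (exponential nearsightedness).** *Let $T>0$. There are $C,\kappa>0$, depending only on $M,L,T$, such that the following hold.*

*(a) Every $m\in\mathcal M(M,L)$ has exactly one global state.*

*(b) Any two states in $B_R(x)$ satisfying (1.4), with nuclei $m_1,m_2\in\mathcal M(M,L)$, obey*
$$\big(|\psi_1-\psi_2|+|\nabla\psi_1-\nabla\psi_2|+|\rho_1-\rho_2|+|e_1-e_2|\big)(x)\le C\int_{B_R(x)}e^{-\kappa|x-y|}\,d|m_1-m_2|(y)+Ce^{-\kappa R}.$$
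*For global states one may take $R=\infty$.*

*(c) Defects of any size are perfectly screened: if $|m_1-m_2|$ has finite mass, the global states satisfy $\int(\rho_1-\rho_2)=\int d(m_1-m_2)$.*

*(d) Let $m=\sum_jZ_j\delta_{y_j}\in\mathcal M(M,L)$, with distinct, locally finite positions. The force $F_i=-Z_i\nabla\big(\phi-Z_i|\cdot-y_i|^{-1}\big)(y_i)$ is differentiable in $y_j$ for $j\ne i$, and*
$$\Big|\frac{\partial F_i}{\partial y_j}\Big|\le CZ_iZ_j\,e^{-\kappa|y_i-y_j|}\qquad\text{if }|y_i-y_j|>1 .$$

Part (d) extends the positive-temperature theorem of [CLT] to arbitrary arrangements of point nuclei. By (b), the $\mathcal E$-measure of the Voronoi cell of a nucleus is an exponentially local site energy.

The next theorem is uniform down to $T=0$. Fix a real radial $\chi_1\in C_c^\infty(B_{1/2})$ with $\|\chi_1\|_2=1$, equal to a nonzero constant on $B_{1/4}$. Put $\chi_R=R^{-3/2}\chi_1(\cdot/R)$.

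**Theorem 3 (nearsightedness without a gap).** *Consider two states in $\Omega$ with the same $m\in\mathcal M(M)$ and the same $T\in[0,T_0]$. Let $u=\phi_1-\phi_2$. For every real $\chi\in C_c^\infty(\Omega)$,*
$$\int|\nabla(\chi u)|^2\le\int|\nabla\chi|^2\big(u^2+4\pi\rho_1+4\pi\rho_2\big).\tag{1.5}$$
*If $\Omega=B_R(x)$, $R\ge8$, and $|\psi_j|\le A$ on $B_{R/2}(x)$, then, with $C=C(M,T_0,A)$,*
$$\frac1{|B_{R/4}|}\int_{B_{R/4}(x)}|\nabla u|^2\le\frac C{R^2},\qquad \big|\chi_R^2*(\mathcal E_1-\mathcal E_2)(x)\big|\le\frac C{R^2}.\tag{1.6}$$

Write $\tau_xm=m(\cdot+x)$ and $\Lambda_n=[-n,n)^3$.

**Theorem 4 (finite-range potentials and thermodynamic limit).** *Let $T=0$.*

*(a) For each $R\ge8$ there is an $O(3)$-invariant function $\mathcal V_R$ on $\mathcal M(M)$, depending only on $m|_{B_R}$, such that every neutral molecule with $m\in\mathcal M(M)$ satisfies*
$$\Big|E(m)-\int\mathcal V_R(\tau_xm)\,dx\Big|\le\frac{C(M)}{R^2}\,\big|\{x:\operatorname{dist}(x,\operatorname{supp}m)<R\}\big| .$$

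*(b) Fix $0\neq m\in\mathcal M(M)$ and any global state for $m$. Let $\psi_n,\rho_n$ and the total energy $E_n$ belong either to the neutral molecule with nuclei $m1_{\Lambda_n}$, or to a supercell state on $\Lambda_n$ with these nuclei. Then*
$$|E_n-\mathcal E(\Lambda_n)|+\int_{\Lambda_n}\big(|\nabla\psi_n-\nabla\psi|^2+|\rho_n-\rho|^2\big)=o(|\Lambda_n|).$$

Assigning each $x$ in (a) to its nearest nucleus gives a sum of site energies with cutoff $2R$. For bulk matter the error is $O(R^{-2})$ per atom.

**Theorem 5 (disordered crystals).** *Let $T=0$ and $G=\mathbb Z^3$ or $\mathbb R^3$. Let $m\ne0$ be a $G$-stationary ergodic random element of $\mathcal M(M)$.*

*(a) There is a global state with $|\psi|\le A_M$ that depends measurably on $m$ and is covariant under $G$. Any two measurable covariant global states have the same $\rho$ and $\nabla\phi$ almost surely.*

*(b) Almost surely, Theorem 4(b) applies to this state, and $E_n/|\Lambda_n|\to\mathbb E\,\mathcal E([0,1)^3)$.*

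*(c) For $R\geq 8$,*
$$\int_{[0,1)^3}\mathbb E\,\big|\nabla\psi(x)-\mathbb E\big[\nabla\psi(x)\,\big|\,m|_{B_{2R}(x)}\big]\big|^2dx\le C(M)R^{-2}.$$

This settles the Coulomb case left open in [CaLL], for nuclear charges that are uniformly locally bounded.

### 1.4 Sharpness and scope

Three examples with $T=0$ and $\gamma=0$ show the limits of these statements. In the first two, $H$ has Dirichlet conditions on $B_R$.

- For $m=dx$ and $\phi=-R^2-\frac{2\pi}3|x|^2$, the conclusion of Theorem 1(b) fails. So the order $R^2$ in (1.4) is optimal.
- For $m=0$, the potentials $-2$ and $-2+x_1/R$ attain the rate in the first bound of (1.6).
- For $m=\delta_0$, the potential $|x|^{-1}-1$ gives a global state different from the neutral atom. So global states need not be unique at $T=0$.

We do not treat exchange and correlation, track the dependence of $\kappa$ on $T$, or derive pointwise Friedel asymptotics at $T=0$.

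## 2. A local spectral bound

If $u\in D(H)$, then $-\Delta u=\phi u+Hu$ in $\Omega$ in the sense of distributions. The right side is locally integrable, so $u\in L^q_{\rm loc}$ for $q<3$. Each further use of the equation lowers $1/q$ by $1/6$. Hence $u$ is locally bounded, and then $u\in H^2_{\rm loc}(\Omega)$. The restriction map $D(H)\to H^2_{\rm loc}(\Omega)$ is continuous by the closed graph theorem. Conversely, $H^2$ functions with compact support in $\Omega$ belong to $D(H)$.

Let $\Pi_E=1(H\le E)$. Since $H^2_{\rm loc}\subset C^{1/2}_{\rm loc}$, evaluation at $x\in\Omega$ on $\operatorname{Ran}\Pi_E$ is represented by a vector $k_x$ that depends continuously on $x$. Thus $\Pi_E$ has the continuous kernel $\langle k_x,k_y\rangle$, and its density is
$$n_E(x)=\sup\{|u(x)|^2:\ u\in\operatorname{Ran}\Pi_E,\ \|u\|\le1\}.$$
Put $N(E)=(1+E)^{3/2}$ for $E\ge0$ and $N(E)=(1-E)^{-2}$ for $E\le0$. The next lemma does not use Poisson's equation.

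**Lemma 2.1.** *If $B_1(x)\subset\Omega$ and $\|\phi_+\|_{L^{5/2}(B_1(x))}\le P$, then $n_E(x)\le C_PN(E)$.*

*Proof.* We use the familiar device of adding a variable. For a unit vector $u\in\operatorname{Ran}\Pi_E$, set $U(\cdot,s)=\cos(s\sqrt{E-H})\,u$. Then $\|U(\cdot,s)\|\le1$, and
$$-\Delta_{y,s}U=(\phi+E)U\quad\text{in }\Omega\times\mathbb R .$$
By Kato's inequality, $-\Delta|U|\le(\phi_++E_+)|U|$.

Let $r=\frac14(1+E_+)^{-1/2}$, and let $\mathbb B_r\subset\mathbb R^4$ be the ball about $(x,0)$. After rescaling $\mathbb B_r$ to the unit ball, the potential has $L^{5/2}$ norm at most $C(P+1)$. Since $5/2>4/2$, Moser's local boundedness theorem for subsolutions [HL, Theorem 4.1] gives
$$|u(x)|^2\le Cr^{-4}\int_{\mathbb B_r}|U|^2\le Cr^{-3}.$$
This proves the lemma for $E\ge-C$.

For $E<0$, test the equation with $\zeta^2\bar U$, where $\zeta\in C_c^\infty(\mathbb B_1)$. As $\phi_+$ is infinitesimally form-bounded,
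$$(|E|-C)\int\zeta^2|U|^2\le\int|\nabla\zeta|^2|U|^2 .$$
Using this twice gives $\int_{\mathbb B_{1/4}}|U|^2\le C|E|^{-2}$ for large $|E|$. Inserting this in Moser's bound finishes the proof. ∎

For a state, (1.2) gives $\Delta\psi\ge-C_0$, where $C_0=4\pi M\|\eta\|_\infty$. So $\psi$ is locally bounded above, and $\phi_+\in L^{5/2}_{\rm loc}$. Lemma 2.1 applies, with the same proof on smaller balls near $\partial\Omega$.

Now $g_T(H)=-\int f_T(E)\Pi_E\,dE$, and $f_T(H)=-\int f_T'(E)\Pi_E\,dE$ for $T>0$. For $T=0$ we have $\gamma=\Pi_0\gamma\Pi_0$. Hence $\gamma$ and $g_T(H)$ have continuous kernels on $\Omega\times\Omega$. Since $f_T(\lambda)\le\min(1,e^{-\lambda/T_0})$,
$$\rho\le\frac1{T_0}\int_0^\infty e^{-E/T_0}n_E\,dE,\qquad|e|\le\int_{\mathbb R}\min(1,e^{-E/T_0})\,n_E\,dE.\tag{2.1}$$
In particular $\psi\in W^{2,p}_{\rm loc}(\Omega)$ for all finite $p$, and $\psi\in C^1(\Omega)$.

## 3. Proof of Theorem 1

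### 3.1 The upper bound

A deep potential well must hold more electrons than Poisson's equation allows. We make this quantitative.

Let $d(y)=1-|y-x|$. Let $S$ be the maximum of $d^4\psi$ on $\overline{B_1(x)}$, attained at $x_1$. We show $S\le C(M)$, and may assume $S\ge1$. Put $a=\psi(x_1)\ge1$ and $r=d(x_1)/2$. Then
$$ar^4=S/16,\qquad r^{-2}\le16a/S,\qquad\psi\le16a\ \text{ on }B_r(x_1).$$

The function $w=16a-\psi+\frac{C_0}6(r^2-|\cdot-x_1|^2)$ is nonnegative on $B_r(x_1)$. It satisfies $-\Delta w\ge4\pi\rho$ and $w(x_1)\le Ca$. The Green representation at $x_1$ and the weak Harnack inequality [GT, Theorem 8.18] give, respectively,
$$\int_{B_{r/2}(x_1)}\rho\le r\,w(x_1)\le Car,\qquad\int_{B_{r/2}(x_1)}\psi^2\le Ca^2r^3.\tag{3.1}$$

Let $h=\chi_r(\cdot-x_1)$, and consider the coherent states $h_p=e^{ip\cdot y}h$ with $|p|^2\le a/4$. The sub-mean-value property gives $\int h^2\phi\ge\int h^2\psi\ge a-C_0$. Hence, if $S$ is large enough,
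$$\langle h_p,Hh_p\rangle\le a/4+Cr^{-2}-a+C_0\le-a/2 .$$
By (3.1), $\|h\psi\|_2\le Ca$. By Hardy's inequality, $\|h\,(Y*m)\|_2\le C/r$. So $\|Hh_p\|\le Ca$.

Since $-\langle h_p,Hh_p\rangle\le\|1(H<0)h_p\|\,\|Hh_p\|$, we get $\|1(H<0)h_p\|\ge c$. At every temperature $\gamma\ge\frac121(H<0)$. Plancherel's formula therefore yields
$$\int h^2\rho=(2\pi)^{-3}\int_{\mathbb R^3}\langle h_p,\gamma h_p\rangle\,dp\ge ca^{3/2}.$$
By (3.1), the left side is at most $Car^{-2}$. Thus $ar^4\le C$, and $\psi(x)\le S\le C$.

The same bound holds at every point of $B_1(x)$. Lemma 2.1 and (2.1) then bound $\rho(x)$ and $e(x)$. This proves (a).

### 3.2 The lower bound

Choose a probability density $\sigma\in C_c^\infty(B_{2L})$ that is positive on $\overline{B_L}$. Then $\sigma*m\ge c_1>0$. Put $w=-\sigma*\phi$, so that $\Delta w=4\pi\,\sigma*(m-\rho)$.

Suppose $B_{7L}(y)\subset\Omega$. By (a), $C-\psi$ is nonnegative with bounded Laplacian on $B_{4L}(y)$. Its $\sigma$-average about $y$ is $w(y)+O(1)$. Harnack's inequality gives
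$$c\,w(y)-C\le-\psi\le C\,w(y)_++C\quad\text{on }B_{3L}(y).\tag{3.2}$$

If $\psi\le-a$ on $B_{3L}(y)$, then Lemma 2.1 applied to $H-a$ gives $n_E\le CN(E-a)$ on $B_{2L}(y)$. By (2.1) and dominated convergence, $\rho\le c_1/2$ there once $a$ is large. So there is $A_0=A_0(M,L,T_0)\ge0$ such that
$$w(y)>A_0\quad\Longrightarrow\quad\Delta w(y)\ge2\pi c_1 .\tag{3.3}$$

We finish with Caffarelli's nondegeneracy argument for obstacle problems. Suppose $w(y_0)>A_0$ for some $y_0\in B_{R/2}(x)$. By (3.3) and $2\pi>6$, the maximum of $w-c_1|\cdot-y_0|^2$ over $\overline{B_{R/4}(y_0)}$ is attained on the boundary. Thus $w>c_1R^2/16$ somewhere, which contradicts (1.4) if $c_0=c_1/16$.

Hence $w\le A_0$ on $B_{R/2}(x)$. Now (3.2) and the interior gradient estimate give the bound in (b).

A global state satisfies (1.4) for all large $R$. On a torus, (3.3) at a maximum point gives $w\le A_0$ directly. This proves (b).

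### 3.3 Neutral molecules

We recall the existence argument of [LS, S]. Let $Z=m(\mathbb R^3)$. The direct method gives a minimizer of (1.3) under the relaxed constraint $\operatorname{Tr}\gamma\le Z$. It also minimizes $\gamma'\mapsto\operatorname{Tr}(h\gamma')$ on the same convex set, where $h=-\Delta-|x|^{-1}*(m-\rho)$.

If $\operatorname{Tr}\gamma<Z$, then $\gamma\ge1(h<0)$. But by Newton's theorem, radial test functions on large annuli give $h$ infinitely many negative eigenvalues, a contradiction. So $\operatorname{Tr}\gamma=Z$, and $1(h<\mu)\le\gamma\le1(h\le\mu)$ for some $\mu\le0$. Thus
$$\phi=\mu+|x|^{-1}*(m-\rho)$$
defines a global state, and $\rho\le C_1(M)$ by (a).

For the lower bound we construct a subharmonic function, in the spirit of Benguria and Lieb's argument for TFW theory [BL]. The operator $\gamma$ is diagonal in eigenfunctions of $H$ with nonpositive eigenvalues. Each such eigenfunction satisfies $\Delta|u|^2\ge-2\phi|u|^2$, so $\Delta\rho\ge-2\phi\rho$. Therefore $w=\rho-\phi$ satisfies
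$$\Delta w\ge4\pi m+F,\qquad F=-2(\phi+2\pi)\rho .$$

Put $A=C_1+2\pi$. Then $F\ge0$ on $\{w>A\}$. Kato's inequality, in the form of [B, Lemma A.1], says that $\Delta v\ge F\in L^1_{\rm loc}$ implies $\Delta v_+\ge1_{\{v>0\}}F$. Hence $s=(w-A)_+$ is subharmonic on $\mathbb R^3$. It cannot be a positive constant, since then $0=\Delta w\ge4\pi m$.

We claim $s=0$. Denote spherical means about the origin by a bar. The function $\bar s$ is nondecreasing. Since $\phi\to\mu$ at infinity and $\rho\in L^1$, its limit is $\bar s(\infty)=(-\mu-A)_+$. If this limit is zero, the claim follows.

Otherwise $s=\rho-\phi-A$ near infinity. Neutrality and Newton's theorem give $\bar\phi(r)=\mu+o(1/r)$. Therefore
$$\frac{(\Delta s)(B_r)}{4\pi r}\le\int_r^\infty\frac{(\Delta s)(B_t)}{4\pi t^2}\,dt=\bar s(\infty)-\bar s(r)\le o(1/r).$$
So $\Delta s=0$, and by Liouville's theorem $s$ is a positive constant. This has been excluded.

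Thus $\phi\ge-A$. The same holds on a torus, where every subharmonic function is constant. In both cases $-A-Y*m\le\psi\le C$ and $|\Delta\psi|\le C$. Interior estimates give $|\psi|\le A_M$.

### 3.4 Compactness

Let $\mathcal S$ be the set of global states $(m,\psi,\gamma)$ at $T=0$ with $m\in\mathcal M(M)$ and $|\psi|\le A_M$. We use vague convergence for $m$, $C^1_{\rm loc}$ convergence for $\psi$, and weak operator convergence for $\gamma$.

**Lemma 3.1.** *The space $\mathcal S$ is compact and metrizable. On $\mathcal S$, the density $\rho$ is uniformly bounded in $C^{1/2}$, and $\mathcal E$ depends vaguely continuously on the state.*

*Proof.* By (a) and (1.2), $\psi$ is bounded in $C^{1,1/2}$. So every sequence has a subsequence converging to some triple $(m,\psi,\gamma)$. Approximating $Y$ in $L^2$ by continuous functions shows that $\phi_n\to\phi$ in $L^2_{\rm loc}$.

Potentials in $L^2_u$ are infinitesimally $\Delta$-bounded, so $C_c^\infty$ is a common core. Hence $H_n\to H$ in the strong resolvent sense. Passing to the limit in $\theta(H_n)\le\gamma_n\le\theta'(H_n)$, for bounded continuous $\theta\le1_{(-\infty,0)}$ and $\theta'\ge1_{(-\infty,0]}$, gives $1(H<0)\le\gamma\le1(H\le0)$.

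The operators $D_n=(1-\Delta)\gamma_n(1-\Delta)$ are uniformly bounded, so they converge weakly. We have $\rho_n(x)=\langle q_x,D_nq_x\rangle$, where $q_x=(1-\Delta)^{-1}\delta_x$ satisfies $\|q_x-q_y\|_2\le C|x-y|^{1/2}$. Hence $\rho_n$ is bounded in $C^{1/2}$ and converges locally uniformly to $\rho$. The same argument applies to $g_0(H_n)$ and $e_n$. So Poisson's equation and $\mathcal E$ pass to the limit. ∎

Applying the lemma to the neutral molecules with nuclei $m1_{B_n}$ gives a global state for every $m\ne0$. For $m=0$, take $\psi=0$ and $\gamma=0$. Theorem 1 is proved. ∎

## 4. Proof of Theorem 2

Fix $T>0$ and $P>0$. Let $\mathcal P$ be the set of real $V$ with $\|V\|_{2,u}\le P$ and $V\ge-P$. For $V\in\mathcal P$, the operator $H_V=-\Delta-V$ has domain $H^2(\mathbb R^3)$, and $H_V\ge-E_*$ for some $E_*(P)\ge1$. Constants in §§4.1–4.3 depend only on $P$ and $T$.

### 4.1 The response kernel

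Write $\langle z\rangle=(1+|z|^2)^{1/2}$. For $b\ge2E_*$, let $\Gamma_b$ be the clockwise boundary of
$$\{z:\ \operatorname{Re}z>-b,\ \ |\operatorname{Im}z|<\pi T/2+|\operatorname{Re}z|\},$$
and write $\oint=\frac1{2\pi i}\int_{\Gamma_b}dz$. If $H\ge-b/2$, then $\|(H-z)^{-1}\|\le C/\langle z\rangle$ on $\Gamma_b$, uniformly in $b$.

Let $F$ be $f_T$, $g_T$ or $e^{-z/2T}$. Each is holomorphic in this region and decays exponentially as $\operatorname{Re}z\to+\infty$. The first two are $O(\langle z\rangle)$, uniformly in $b$. We have
$$F(H)=\oint F(z)(H-z)^{-1},\qquad\oint F(z)=0 .$$

For a kernel $A$, put $\|A\|_{(\alpha)}=\operatorname{ess\,sup}_x\|e^{\alpha|x-\cdot|}A(x,\cdot)\|_2$. The kernel of $G_V(z)=(H_V-z)^{-1}$ is symmetric, because $V$ is real.

**Lemma 4.1.** *There is $\kappa_1>0$ such that, for $V,V'\in\mathcal P$, $z\in\Gamma_b$ and $\kappa_z=\kappa_1\langle z\rangle^{1/2}$,*
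$$\|G_V(z)\|_{(\kappa_z)}\le C,\qquad\|G_V(z)-G_{V'}(z)\|_{(\kappa_z)}\le C\|V-V'\|_{2,u}.$$

*Proof.* This is the Combes–Thomas argument [CT]. We have $\|G_V\|\le C/\langle z\rangle$ and $\|G_V\|_{L^2\to H^2}\le C$, hence $\|\nabla G_V\|\le C\langle z\rangle^{-1/2}$. For $|a|\le c\langle z\rangle^{1/2}$, the operator
$$e^{a\cdot x}G_Ve^{-a\cdot x}=G_V\big(1+(2a\cdot\nabla-a^2)G_V\big)^{-1}$$
is therefore bounded from $L^2$ to $H^2\subset L^\infty$. Taking $a$ along the six coordinate directions gives the first bound.

For the second, conjugate the identity $G_V-G_{V'}=G_V(V-V')G_{V'}$ in the same way, and use $\|Wu\|_2\le C\|W\|_{2,u}\|u\|_{H^2}$. ∎

Until §4.3, take $b=2E_*$. Write $G_V(z)=R_V+S_V(z)$, where $R_V=G_V(-b)$ and $S_V(z)=(z+b)R_VG_V(z)$. By the Cauchy–Schwarz inequality, $S_V(z)$ has a continuous kernel bounded by $C\langle z\rangle e^{-\kappa_1|x-y|}$. Since $F(H_V)=\oint FS_V$,
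$$|F(H_V)(x,y)|\le Ce^{-\kappa_1|x-y|}.\tag{4.1}$$

Let $\rho^F[V]$ be the density of $F(H_V)$. For $V_1,V_2\in\mathcal P$, the resolvent identity gives
$$\rho^F[V_1]-\rho^F[V_2]=K^F_{V_1,V_2}(V_1-V_2),\qquad K^F_{V_1,V_2}(x,y)=\oint F(z)\,G_1(z;x,y)\,G_2(z;x,y).\tag{4.2}$$
Taking the diagonal is legitimate: by Lemma 4.1, $\zeta G_j|V_1-V_2|^{1/2}$ is Hilbert–Schmidt for $\zeta\in C_c$, uniformly in $z$.

The kernel $K^F$ is real and symmetric. As pointwise products of kernels, $G_1G_2=R_1R_2+S_1G_2+R_1S_2$. The first term does not depend on $z$ and integrates to zero. Lemma 4.1 therefore gives
$$\|K^F_{V_1,V_2}\|_{(\kappa_1)}\le C,\qquad\|K^F_{V_1,V_2}-K^F_{V_1',V_2}\|_{(\kappa_1)}\le C\|V_1-V_1'\|_{2,u}.\tag{4.3}$$

Let $K$ be any symmetric kernel with $\|K\|_{(\kappa_1)}\le1$. Then $1_{B_1(x)}K1_{B_1(y)}$ has norm $O(e^{-\kappa_1|x-y|})$ from $L^2$ to $L^\infty$. By duality the same holds from $L^1$ to $L^2$, and by interpolation from $L^{4/3}$ to $L^4$. For a small $\kappa\le\kappa_1/2$, fixed below, define
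$$[h]_p(x)=\int e^{-\kappa|x-y|}\|h\|_{L^p(B_1(y))}\,dy .$$
It follows that
$$|Kh|\le C[h]_2,\qquad[Kh]_4\le C[h]_{4/3},\qquad|h|\le I\ \Rightarrow\ |Kh|\le CI,\tag{4.4}$$
where $I\ge0$ is any function satisfying $I(x)\le e^{\kappa|x-y|}I(y)$.

### 4.2 Screening

**Lemma 4.2.** *Let $K=K^{f_T}_{V_1,V_2}$ and $\mathcal L=-\Delta+4\pi K$. If $\kappa$ is small enough, then for every $h\in L^4_u$ the equation $\mathcal Lv=h$ has a unique solution in $H^2_u$, and*
$$|v|+|\nabla v|\le C[h]_4 .$$

*Proof.* We first prove coercivity. Let $w\in C_c^\infty$ be real. The operator $R_1^{1/2}wR_2^{1/2}$ is Hilbert–Schmidt. Take its joint spectral measure for left multiplication by $H_{V_1}$ and right multiplication by $H_{V_2}$, and multiply that measure by $(\lambda+b)(\mu+b)$. This gives a positive measure $\omega$ on $[-E_*,\infty)^2$ such that
$$\operatorname{Tr}\big(\alpha(H_{V_1})\,w\,\beta(H_{V_2})\,w\big)=\int\alpha(\lambda)\beta(\mu)\,d\omega$$
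whenever $\alpha,\beta=O(\langle\cdot\rangle^{-1})$. Consequently
$$\langle w,Kw\rangle=\oint f_T(z)\operatorname{Tr}(G_1wG_2w)=\int\frac{f_T(\lambda)-f_T(\mu)}{\mu-\lambda}\,d\omega\ \ge0 .$$
For $\lambda,\mu\ge-E_*$,
$$\frac{f_T(\lambda)-f_T(\mu)}{\mu-\lambda}=\frac{\sinh\frac{\mu-\lambda}{2T}}{2(\mu-\lambda)\cosh\frac\lambda{2T}\cosh\frac\mu{2T}}\ge c\,e^{-\lambda/2T}e^{-\mu/2T}.$$

Let $p(x,y)$ be the product of the kernels of $e^{-H_{V_1}/2T}$ and $e^{-H_{V_2}/2T}$. Since $V_j\ge-P$, the Feynman–Kac formula gives $p\ge0$ and $\int p(x,y)\,dy\ge c$. By (4.1), $p\le Ce^{-\kappa_1|x-y|}$. Therefore
$$\langle w,Kw\rangle\ge c\iint p\,w(x)w(y)=c\iint p\,\Big(w(x)^2-\tfrac12\big(w(x)-w(y)\big)^2\Big)\ge c'\|w\|_2^2-C\|\nabla w\|_2^2 .$$
Combining a small multiple of this bound with $K\ge0$ gives $\mathcal L\ge c(1-\Delta)$. As $K$ is bounded on $L^2$, the operator $\mathcal L:H^2\to L^2$ has an inverse of norm at most $C$.

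Now let $\theta=e^{-\kappa\langle\cdot-x\rangle}$ and $v\in H^2_u$. We have $|1-\theta(y)/\theta(y')|\le\kappa|y-y'|e^{\kappa|y-y'|}$. Schur's test and (4.3) give $\|[\mathcal L,\theta]v\|_2\le C\kappa\|\theta v\|_{H^1}$. For small $\kappa$ we conclude that
$$\|\theta v\|_{H^2}\le C\|\theta\mathcal Lv\|_2 .$$

This proves uniqueness. Applied to $\mathcal L^{-1}(h1_{B_n})$ and to differences of these functions, it proves existence. It also gives $|v|\le C[h]_4$. By (4.4), $|Kv|\le C[h]_4$. The interior $W^{2,4}$ estimate for $-\Delta v=h-4\pi Kv$ then bounds $\nabla v$. ∎

### 4.3 Independence of the exterior

**Lemma 4.3.** *Consider a state in $B_d(x)$, $d\ge6$, whose potential agrees there with some $V\in\mathcal P$. Then*
$$|\rho(x)-\rho^{f_T}[V](x)|+|e(x)-\rho^{g_T}[V](x)|\le Ce^{-cd}.$$

*Proof.* Choose $b\ge2E_*$ with $H\ge-b/2$, and let $z\in\Gamma_b$. Take $\zeta\in C_c^\infty(B_{d-1}(x))$, equal to $1$ on $B_{d-2}(x)$, with bounded derivatives. Put $D=[-\Delta,\zeta]$.

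Let $h\in L^2$ be supported in $B_1(x)$ with $\|h\|_1=1$, and set $w=G_V(z)h$. By Lemma 4.1, $\|w\|_2\le C$, and the $L^2$ norm of $w$ outside $B_{d-3}(x)$ is at most $Ce^{-\kappa_z(d-4)}$. Since $(H_V-z)w=0$ there, Caccioppoli's inequality gives
$$\|Dw\|_2\le\delta_z:=C\langle z\rangle^{1/2}e^{-\kappa_z(d-4)}.$$

Now $(H-z)\zeta w=h+Dw$, so
$$(H-z)^{-1}h=\zeta w-(H-z)^{-1}Dw .$$
In particular $\|(H-z)^{-1}h\|\le C$, and the same holds for $\bar z$. Hence
$$\big|\langle h,\big((H-z)^{-1}-G_V(z)\big)h\rangle\big|\le\|(H-\bar z)^{-1}h\|\,\|Dw\|_2\le C\delta_z .$$

We have $\int_{\Gamma_b}\langle z\rangle\delta_z\,|dz|\le Ce^{-cd}$, uniformly in $b$. Integrate against $f_T$ or $g_T$, and let $h$ concentrate at $x$. The kernels are continuous, so the claim follows. ∎

### 4.4 Conclusion of the proof

**Part (b).** Take $x=0$ and $r=R/2$. By Theorem 1(b), $V_j=\phi_j1_{B_r}$ belongs to $\mathcal P$ for some $P=P(M,L,T)$. Let $\zeta\in C_c^\infty(B_r)$ equal $1$ on $B_{r-1}$, with bounded derivatives. Put
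$$\nu=(m_1-m_2)1_{B_R},\qquad v=\zeta(\psi_1-\psi_2),\qquad\varepsilon(y)=e^{-c(r-|y|)_+},$$
with $c>0$ small.

The function $V_1-V_2-(v+Y*\nu)$ vanishes on $B_{r-1}$ and is bounded in $L^2_u$. Lemma 4.3, (4.2) and (4.4) give, on $B_r$,
$$\rho_1-\rho_2=K(v+Y*\nu)+O(\varepsilon),\qquad e_1-e_2=K^{g_T}_{V_1,V_2}(v+Y*\nu)+O(\varepsilon).\tag{4.5}$$
Within distance $6$ of $\partial B_r$, these hold simply because all terms are bounded. With (1.2) we obtain
$$\mathcal Lv=4\pi\big(\eta*\nu-K(Y*\nu)\big)+O(\varepsilon)$$
on $B_{r-1}$. This also holds outside $B_{r-1}$, where all terms are bounded and $\varepsilon\ge c$.

Let $I(y)=\int e^{-\kappa|y-y'|}\big(d|\nu|(y')+\varepsilon(y')\,dy'\big)$. Then $[\eta*\nu]_4+[Y*\nu]_2+[\varepsilon]_4\le CI$. Lemma 4.2 and (4.4) give $|v|+|\nabla v|\le CI$. By (4.4) and (4.5), the differences of $\rho$ and $e$ are also bounded by $CI$.

Finally, $I(0)\le\int e^{-\kappa|y|}\,d|\nu|+Ce^{-c'R}$. This proves (b), with the rate $\min(\kappa,c')$. For global states, let $R\to\infty$.

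**Part (a).** Uniqueness follows from (b). For existence, note that $\phi=0$ is a global state for the constant charge $\bar m=\rho^{f_T}[0]\,dx$. The measures $m_t=(1-t)\bar m+tm$, $0\le t\le1$, lie in a single class $\mathcal M(M',L')$.

Suppose $m_t$ has a global state with potential $\phi$. By Theorem 1(b), its regular part $\psi$ is bounded independently of $t$. Let $\nu=m_{t+\delta}-m_t$, $K=K^{f_T}_{\phi,\phi}$ and $W=v+Y*\nu$. By (4.2), $\phi+W$ gives a global state for $m_{t+\delta}$ if $v\in L^\infty$ solves
$$v=4\pi\mathcal L^{-1}\Big(\eta*\nu-K(Y*\nu)-\big(K^{f_T}_{\phi+W,\phi}-K\big)W\Big).\tag{4.6}$$

For $\|v\|_\infty\le1$, all the potentials involved lie in one class $\mathcal P$. By (4.3) and Lemma 4.2, the right side of (4.6) is $O(\delta)$ in $L^\infty$ at $v=0$. On the ball $\|v\|_\infty\le s\le1$, its Lipschitz constant is $O(s+\delta)$.

The contraction principle therefore solves (4.6) for $\delta\le\delta_0$, with $\delta_0$ independent of $t$. Finitely many steps reach $t=1$.

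**Part (c).** By (b), $\psi_1-\psi_2$ and $\rho_1-\rho_2$ are integrable. Test the difference of the two equations (1.2) against $\zeta(\cdot/n)$, where $\zeta\in C_c^\infty$ and $\zeta(0)=1$. Letting $n\to\infty$ gives the claim.

**Part (d).** Move $y_j$ to $y_j+h$, with $|h|$ small. The new measure lies in $\mathcal M(2M,L+1)$. Put
$$\nu=Z_j(\delta_{y_j+h}-\delta_{y_j}),\qquad v=\psi_h-\psi,\qquad W=v+Y*\nu,\qquad K_h=K^{f_T}_{\phi+W,\phi}.$$
Since $Y\in W^{1,4/3}(\mathbb R^3)$,
$$Y*\nu=-Z_j\,h\cdot\nabla Y(\cdot-y_j)+o(|h|)\quad\text{in }L^{4/3}.$$

Apply Lemma 4.2 and (4.4) to the equation $(-\Delta+4\pi K_h)v=4\pi(\eta*\nu-K_h(Y*\nu))$. This gives $\|v\|_\infty=O(|h|)$. Hence $\|W\|_{4/3,u}=O(|h|)$ and $\|W\|_{2,u}\to0$.

By (4.3) and (4.4), $(K_h-K)W=o(|h|)$ in $L^4_u$. So (4.6) shows that $\psi$ is differentiable in $y_j$ in the $C^1$ norm, with
$$\partial_{y_j}\psi=-4\pi Z_j\,\mathcal L^{-1}\big(\nabla\eta(\cdot-y_j)-K\nabla Y(\cdot-y_j)\big).$$
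By Lemma 4.2 and (4.4), $|\nabla\partial_{y_j}\psi(x)|\le CZ_je^{-\kappa|x-y_j|}$. Since
$$F_i=-Z_i\nabla\psi(y_i)-Z_i\sum_{k\ne i}Z_k\nabla Y(y_i-y_k),$$
part (d) follows. ∎

## 5. Proofs of Theorems 3 and 4

For a finite system, $\operatorname{Tr}g_T(-\Delta-\phi)$ is concave in $\phi$. The next lemma localizes this fact, with an error that needs no information on the spectrum near the Fermi level.

**Lemma 5.1 (local concavity).** *For two states in $\Omega$ at the same temperature, and real $\chi\in C_c^\infty(\Omega)$,*
$$\int\chi^2(e_1-e_2)\le-\int\chi^2(\phi_1-\phi_2)\rho_2+\int|\nabla\chi|^2\rho_2 .$$

*Proof.* First let $T=0$. Let $(a_k)$ be an orthonormal basis of the Hilbert space of the second state, and put $u_k=\gamma_2^{1/2}a_k\in D(H_2)$. Since $H_2\gamma_2=g_0(H_2)$, we have in $\Omega$
$$\sum_k|u_k|^2=\rho_2,\qquad\sum_k\bar u_k\,H_2u_k=e_2 .$$

By §2, $\chi u_k\in D(H_1)$. Since $\gamma_2\le1$, we have $\sum_k|\chi u_k\rangle\langle\chi u_k|\le\chi^2$ on the Hilbert space of the first state. Using $H_1\ge g_0(H_1)$ and then $g_0(H_1)\le0$, we get
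$$\sum_k\langle\chi u_k,H_1\chi u_k\rangle\ge\sum_k\langle\chi u_k,g_0(H_1)\chi u_k\rangle\ge\int\chi^2e_1 .$$
On the other hand, integration by parts (the IMS formula) gives
$$\langle\chi u_k,H_1\chi u_k\rangle=\operatorname{Re}\int\chi^2\bar u_kH_2u_k+\int\big(|\nabla\chi|^2-\chi^2(\phi_1-\phi_2)\big)|u_k|^2 .$$
Summing over $k$ proves the claim for $T=0$.

Poisson's equation was not used. For $T>0$ we may therefore apply the result to $H_j-E$ and $1(H_j\le E)$, and integrate against $-f_T'(E)\,dE$. This averaging turns $f_0(\lambda-E)$ into $f_T(\lambda)$ and $g_0(\lambda-E)$ into $g_T(\lambda)$. ∎

**Proof of Theorem 3.** Add Lemma 5.1 to the same inequality with the indices exchanged:
$$\int\chi^2u\,(\rho_1-\rho_2)\ge-\int|\nabla\chi|^2(\rho_1+\rho_2).$$
We have $\Delta u=4\pi(\rho_1-\rho_2)$ and
$$\int|\nabla(\chi u)|^2=\int|\nabla\chi|^2u^2-\int\chi^2u\Delta u .\tag{5.1}$$
Together these give (1.5).

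Now take $\chi=\chi_R(\cdot-x)$. On its support, $u$ is bounded by assumption and $\rho_j$ is bounded by Theorem 1(a). So $\|\chi\nabla u\|_2\le C/R$, which gives the first bound in (1.6).

For the energy, write $\phi_1\rho_1-\phi_2\rho_2=u\rho_2+\phi_1(\rho_1-\rho_2)$. Lemma 5.1 gives
$$\int\chi^2\,d(\mathcal E_1-\mathcal E_2)\le\int|\nabla\chi|^2\rho_2+\frac12\int\chi^2u\,d(m-\rho_2)+\frac12\int\chi^2\phi_1(\rho_1-\rho_2).$$
Test Poisson's equation for $\phi_2$ against $\chi^2u\in H^2$. The last two terms become
$$\frac1{8\pi}\int\Big(\chi^2\phi_1\Delta u-\phi_2\Delta(\chi^2u)\Big)=\frac1{8\pi}\int\Big(\chi^2u\Delta u-4\phi_2\,\chi\nabla\chi\cdot\nabla u-\phi_2\,u\,\Delta(\chi^2)\Big).$$

The first term is at most $CR^{-2}$ by (5.1). The second is at most $C\|\phi_2\nabla\chi\|_2\|\chi\nabla u\|_2\le CR^{-2}$. The third is at most $CR^{-2}$, because $|\Delta(\chi^2)|\le CR^{-5}$. Exchanging the two states gives the opposite inequality. ∎

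**Proof of Theorem 4.** (a) If $m(B_R)=0$, put $\mathcal V_R(m)=0$. Otherwise let $\mathcal V_R(m)$ be the minimum of $\int\chi_R^2\,d\mathcal E$ over the states in $\mathcal S$ with nuclei $m1_{B_R}$. By Lemma 3.1, the minimum exists and is lower semicontinuous in $m1_{B_R}$. So $\mathcal V_R$ is measurable. It is $O(3)$-invariant by construction.

Let $N_r$ be the open $r$-neighbourhood of $\operatorname{supp}m$. We have $E(m)=\int(\chi_R^2*\mathcal E)\,dx$. Theorems 1(c) and 3 give
$$|(\chi_R^2*\mathcal E)(x)-\mathcal V_R(\tau_xm)|\le CR^{-2}\qquad\text{for }x\in N_R .$$

It remains to bound the contribution from outside $N_R$. Choose a smooth $0\le\zeta\le1$, equal to $1$ on $N_{R/8}$ and $0$ outside $N_{R/2}$, with $|\Delta\zeta|\le CR^{-2}$. Outside $N_1$ we have $|\phi|\le A_M$. Also $|e|\le C\rho$, since $H\ge-C$. By neutrality,
$$\int_{N_R^c}|\chi_R^2*\mathcal E|\le C\int(1-\zeta)\rho=C\int\zeta\,d(m-\rho)=-\frac C{4\pi}\int\phi\,\Delta\zeta\le CR^{-2}|N_R| .\tag{5.2}$$
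This proves (a).

(b) The periodized nuclei lie in $\mathcal M(8M)$, so Theorem 1(c) bounds $\psi_n$ in both cases. Take $R=n^{1/3}$, and integrate (1.6) over the centres $x$ with $B_R(x)\subset\Lambda_n$.

The layer within distance $2R$ of $\partial\Lambda_n$ contributes $O(Rn^2)$, because $\nabla\psi_n$, $\nabla\psi$ and the energy measures are uniformly locally bounded. For molecules, (5.2) controls the remaining exterior. Thus
$$|E_n-\mathcal E(\Lambda_n)|+\int_{\Lambda_n}|\nabla\psi_n-\nabla\psi|^2\le Cn^{-2/3}|\Lambda_n| .$$

In $\Lambda_{n-1}$ we have $4\pi(\rho_n-\rho)=\Delta(\psi_n-\psi)$. The densities are uniformly $C^{1/2}$, by the proof of Lemma 3.1. Mollifying at a scale $\delta\le1$ therefore bounds the mean of $|\rho_n-\rho|^2$ over $\Lambda_n$ by $C(\delta+\delta^{-2}n^{-2/3})$. Let $n\to\infty$ and then $\delta\to0$. ∎

## 6. Proof of Theorem 5

**Uniqueness.** Consider a jointly stationary pair of global states with the same nuclei. Take the expectation of the first bound in (1.6) on the invariant event $\{\|\psi_1\|_\infty,\|\psi_2\|_\infty\le A\}$. By stationarity, letting $R\to\infty$ shows that $\nabla\psi_1=\nabla\psi_2$ almost surely on this event. As $A$ is arbitrary, this holds almost surely. Then $\rho_1=\rho_2$ by (1.2).

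**Existence.** The projection $\mathcal S\to\mathcal M(M)$ is a continuous surjection of compact metric spaces that commutes with translations. Let $\mathbb P$ be the law of $m$. The probability measures on $\mathcal S$ that project to $\mathbb P$ form a nonempty, compact, convex, $G$-invariant set. By the Markov–Kakutani theorem, this set contains an invariant measure $\mathbb Q$. Disintegrate it as $\mathbb Q=\int\mathbb Q_m\,d\mathbb P$.

The measure $\int\mathbb Q_m\otimes\mathbb Q_m\,d\mathbb P$ describes a jointly stationary pair. By the uniqueness argument, for almost every $m$ the measure $\mathbb Q_m$ is carried by the compact set $\mathcal C_m$ of all states in $\mathcal S$ with nuclei $m$ and one fixed field $\nabla\psi$.

We claim that $\mathcal C_m$ is convex. Two of its elements have the same density, and $\psi_2=\psi_1+c$ with, say, $c\ge0$. If $c=0$, their convex combinations are clearly states. If $c>0$, then
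$$\gamma_1\le1(H_1\le0)\le1(H_1<c)\le\gamma_2 .$$
Equal densities force $\gamma_1=\gamma_2$. This operator then equals $1(H_1\le t)$ for all $0<t<c$, so again the convex combinations are states.

Hence the barycentre of $\mathbb Q_m$ belongs to $\mathcal C_m$. It is measurable in $m$, and it is covariant by uniqueness of the disintegration. This proves (a).

Part (b) follows from Theorem 4(b) and the ergodic theorem for the stationary measure $\mathcal E$.

**Part (c).** Let $m'$ be a conditionally independent copy of $m$ given $m|_{B_R}$. Apply (1.6) to the states of $m$ and $m'$, and take expectations. This bounds the average over $x\in B_{R/4}$ of
$$\mathbb E\,\big|\nabla\psi(x)-\mathbb E\big[\nabla\psi(x)\,\big|\,m|_{B_R}\big]\big|^2$$
by $CR^{-2}$. Conditioning on the larger ball $B_{2R}(x)\supset B_R$ can only decrease this quantity. The resulting function of $x$ is $\mathbb Z^3$-periodic, and (c) follows. ∎

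## References

[B] H. Brezis, *Semilinear equations in $\mathbb R^N$ without condition at infinity*, Appl. Math. Optim. 12 (1984).

[BL] R. Benguria, E. H. Lieb, *The most negative ion in the Thomas–Fermi–von Weizsäcker theory of atoms and molecules*, J. Phys. B 18 (1985).

[CaLL] É. Cancès, S. Lahbabi, M. Lewin, *Mean-field models for disordered crystals*, J. Math. Pures Appl. 100 (2013).

[CDL] É. Cancès, A. Deleurence, M. Lewin, *A new approach to the modeling of local defects in crystals: the reduced Hartree–Fock case*, Comm. Math. Phys. 281 (2008).

[CL] É. Cancès, M. Lewin, *The dielectric permittivity of crystals in the reduced Hartree–Fock approximation*, Arch. Ration. Mech. Anal. 197 (2010).

[CLL1] I. Catto, C. Le Bris, P.-L. Lions, *The Mathematical Theory of Thermodynamic Limits: Thomas–Fermi Type Models*, Oxford, 1998.

[CLL2] I. Catto, C. Le Bris, P.-L. Lions, *On the thermodynamic limit for Hartree–Fock type models*, Ann. Inst. H. Poincaré Anal. Non Linéaire 18 (2001).

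[CLT] É. Cancès, A. Levitt, J. Thomas, *Decay of interatomic force constants in the reduced Hartree–Fock model*, arXiv:2506.09595.

[CO] H. Chen, C. Ortner, *QM/MM methods for crystalline defects. Part 1: Locality of the tight binding model*, Multiscale Model. Simul. 14 (2016).

[CT] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[CZ] I. Chenn, S. Zhang, *On the reduced Hartree–Fock equations with a small Anderson type background charge distribution*, arXiv:2105.00295.

[E] *Kohn–Sham models for encapsulated two-dimensional materials*, arXiv:2606.11785.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HL] Q. Han, F. Lin, *Elliptic Partial Differential Equations*, 2nd ed., Courant Lecture Notes, AMS, 2011.

[K] W. Kohn, *Density functional and density matrix method scaling linearly with the number of atoms*, Phys. Rev. Lett. 76 (1996).

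[La] S. Lahbabi, *The reduced Hartree–Fock model for short-range quantum crystals with defects*, arXiv:1303.1165.

[Le] A. Levitt, *Screening in the finite-temperature reduced Hartree–Fock model*, Arch. Ration. Mech. Anal. 238 (2020).

[LS] E. H. Lieb, B. Simon, *The Hartree–Fock theory for Coulomb systems*, Comm. Math. Phys. 53 (1977).

[NO] F. Q. Nazar, C. Ortner, *Locality of the Thomas–Fermi–von Weizsäcker equations*, Arch. Ration. Mech. Anal. 224 (2017).

[PK] E. Prodan, W. Kohn, *Nearsightedness of electronic matter*, Proc. Natl. Acad. Sci. USA 102 (2005).

[S] J. P. Solovej, *Proof of the ionization conjecture in a reduced Hartree–Fock model*, Invent. Math. 104 (1991).

[T] J. Thomas, *Locality of interatomic interactions in self-consistent tight binding models*, J. Nonlinear Sci. 30 (2020).
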